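\documentclass[10pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{reduction}{Reduction}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}

\title{Minimum Fill-In and Chordal Completion:\\
Almost Logarithmic Inapproximability and an Almost Tight Algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gaussian elimination on a sparse symmetric $n\times n$ matrix creates new
nonzero entries, and their number depends on the order of the pivots. The
minimum fill-in problem minimizes the number of new entries, and the chordal
completion problem minimizes the final number of nonzero entries. Agrawal,
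Klein, and Ravi [1993] and Natanzon, Shamir, and Sharan [SIAM J.\ Comput.\
30(2000)] gave algorithms with polynomial approximation ratios. Wu et al.\
[J.\ Artif.\ Intell.\ Res.\ 49(2014)] excluded constant ratios under the Small
Set Expansion Conjecture, and Cao and Sandeep [arXiv:1606.08141] excluded
polynomial time approximation schemes assuming P$\ne$NP.

We show that neither problem can be approximated within
$(\log n)^{1-\epsilon}$, for any $\epsilon>0$, unless NP has quasi-polynomial
time algorithms. The reduction starts from a constant gap for a cut problem,
which we take from recent preprints of OpenAI and Bonnet. Khot's quasi-random
PCP can replace them if NP has no randomized subexponential-time algorithms.
For chordal completion the exponent is optimal: We give a randomized
polynomial time algorithm with ratio $O(\log n\log\log n)$ on all graphs.
\end{abstract}

\section{Introduction}

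The nonzero pattern of a symmetric matrix is described by a graph $G$, say with
$n$ vertices and $m$ edges. Pivoting on a row turns the remaining neighbors of
its vertex into a clique. As Rose~\cite{rose} observed, finding the best pivot
order thus amounts to finding a smallest set of edges whose addition makes $G$
chordal. Let $\varphi(G)$ be the size of such a set, and let
$\psi(G)=m+\varphi(G)$. Following Cao and Sandeep~\cite{cs}, we speak of
\emph{minimum fill-in} when the objective is $\varphi$ and of \emph{chordal
completion} when it is $\psi$. Both are NP-hard~\cite{yannakakis}. An
$r$-approximate fill-in gives an $r$-approximate chordal completion, because
$m+r\varphi(G)\le r\psi(G)$. Lower bounds for chordal completion therefore
apply to both problems.

The classical approach is nested dissection~\cite{george,lrt}. Agrawal et
al.~\cite{akr} used it to approximate chordal completion within
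$O(m^{1/4}\log^{3.5}n)$, and within $O(\sqrt d\log^4n)$ when the degrees are at
most $d$. For minimum fill-in, Natanzon et al.~\cite{nss} obtained the ratio
$8\varphi(G)$.

The published lower bounds are constants. Wu et al.~\cite{wapl} excluded every
constant ratio under the Small Set Expansion Conjecture. Cao and
Sandeep~\cite{cs} proved that some ratio $1+\epsilon$ is NP-hard to achieve for
both problems. Very recently, OpenAI~\cite{openai} showed that every constant
ratio is NP-hard for uniform sparsest cut, and Bonnet~\cite{bonnet} deduced the
same for treewidth, interval completion, and several layout problems. We raise
the ratio in the theorem of Cao and Sandeep to almost $\log n$.

\begin{theorem}\label{thm:hard}
Let $\epsilon>0$. If minimum fill-in or chordal completion has a polynomial
time algorithm with ratio $(\log n)^{1-\epsilon}$, then
$\mathrm{NP}\subseteq\mathrm{DTIME}(2^{\log^{O(1)}n})$.
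\end{theorem}

The proof uses one lemma of~\cite{bonnet}, which rests on~\cite{openai}; both
are preprints. Since an arbitrarily small constant gap is enough for us, we can
also start from the quasi-random PCP of Khot~\cite{khot}. The resulting
statement is weaker, but its proof is independent of these preprints.

\begin{theorem}\label{thm:hard2}
Under the hypothesis of Theorem~\ref{thm:hard}, \textsc{sat} has a randomized
$2^{O(n^\delta)}$-time algorithm for every $\delta>0$.
\end{theorem}

For chordal completion these bounds are almost tight.

\begin{theorem}\label{thm:alg}
There is a randomized polynomial time algorithm that, given any graph $G$,
finds with high probability a chordal supergraph with
$O(\log n\log\log n)\cdot\psi(G)$ edges.
\end{theorem}

Let us explain where the logarithm comes from. Every chordal supergraph has a
clique that is a balanced separator, so $\psi(G)$ is at least quadratic in the
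size of a smallest balanced separator. This observation underlies the analysis
of nested dissection~\cite{lrt,akr}. We construct graphs in which this size has
a gap of almost $\sqrt{\log n}$, and in which the separator dominates the cost.
They are built from set systems in which either some small set meets few
members of the system, or no small set does. Two ingredients were suggested by
the reduction in~\cite{openai}: forming rare events as conjunctions of
independent ones, and comparing an event with larger events that contain it.

In the other direction, separators can be approximated within
$O(\sqrt{\log n})$~\cite{fhl}, and this ratio also gets squared. The difficulty
is that a separator vertex of high degree may stay adjacent to many of the
pieces. We get rid of such vertices with a version of the structure theorem of
Arora et al.~\cite{arv} that finds smaller sets at a larger distance.

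Section~\ref{sec:basic} gives the reduction from set systems to graphs.
Section~\ref{sec:hard} constructs the set systems and proves
Theorems~\ref{thm:hard} and~\ref{thm:hard2}. Section~\ref{sec:alg} proves
Theorem~\ref{thm:alg}, and Section~\ref{sec:remarks} discusses what remains
open.

\section{The basic reduction}\label{sec:basic}

We use two standard facts. Turning the bags of a tree decomposition into
cliques gives a chordal supergraph, and every chordal graph has a tree
decomposition whose bags are cliques. In particular, every chordal graph has a
clique whose removal leaves at most half of the vertices in each component.

A \emph{system} $\cS=(V,\mu,\cE,\pi)$ consists of a finite set $V$ of at least
two \emph{points}, with a distribution $\mu$, and a finite family $\cE$ of
nonempty subsets of $V$, called \emph{blocks}, with a distribution $\pi$. Blocks
may be repeated. All probabilities are rational, and blocks of probability zero
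are dropped; all points will have positive probability. For $Y\subseteq V$ let
\[
 h(Y)=\Pr_{Q\sim\pi}[Q\cap Y\neq\emptyset].
\]
We call $Y$ a \emph{$(p,q)$-set} if $\mu(Y)=p$ and $h(Y)\le q$. For
$0<\theta\le1$, the system is \emph{$(\theta,\chi)$-dispersing} if
$h(Y)\ge\chi\,\mu(Y)^\theta$ for all $Y\subseteq V$. In this section
$\theta\le1/12$ is fixed, and $p$ is sufficiently small in terms of $\theta$.

\begin{reduction}\label{red:graph}
Given $\cS$ and $p$, let $K=\lceil4p^{-1}\ln(1/p)\rceil$. Form a graph $G$ on
$V^K\times\cE$, in which $(x,Q)$ has weight $\wt(x,Q)=\mu^K(x)\pi(Q)$. Distinct
vertices $(x,Q)$ and $(x',Q')$ are adjacent if $x=x'$, or if $x$ and $x'$ differ
in exactly one coordinate $i$ and
\[
 x'_i\in Q\quad\text{and}\quad x_i\in Q'.
\]
Let $M=|V(G)|$. Obtain $H$ by replacing each vertex $v$ with a clique of
$\lceil M^2\wt(v)\rceil$ copies, and joining all copies of adjacent vertices.
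\end{reduction}

A set of weight $a$ has between $aM^2$ and $aM^2+M$ copies, and
$M\ge2^K\ge p^{-2}$.

\begin{proposition}\label{prop:yes}
If $\cS$ has a $(p,p^{1-\theta})$-set, then $\psi(H)\le p^{2-3\theta}M^4$.
\end{proposition}
\begin{proof}
Let $Y$ be such a set, and let $Z=\{(x,Q):Q\cap Y\ne\emptyset\}$; then
$\wt(Z)\le p^{1-\theta}$. The \emph{pattern} of $(x,Q)$ is $\{i:x_i\in Y\}$.
Adjacent vertices outside $Z$ have the same pattern. Let $C_I$ be the set of
vertices outside $Z$ with pattern $I$. The bags $Z$ and $N[C_I]$, for all $I$,
form a tree decomposition of $G$ whose tree is a star.

The vertices with any given pattern have total weight at most
$(1-p)^K\le p^4$. The pattern of a vertex in $N[C_I]$ differs from $I$ in at
most one element, so $\wt(N[C_I])\le(K+1)p^4\le p^2$. Turn the copies of each
bag into a clique. There are at most $2p^{1-\theta}M^2$ copies of $Z$. Each of
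the at most $2M^2$ other vertices gets degree at most $2p^2M^2$. Hence
$\psi(H)\le(2p^{2-2\theta}+4p^2)M^4\le p^{2-3\theta}M^4$.
\end{proof}

For the other direction we need an inequality of Talagrand~\cite{talagrand}.
Let $\mathcal A\subseteq\{0,1\}^K$ have density $\sigma$. For
$\omega\in\mathcal A$, let $s(\omega)$ be the number of neighbors of $\omega$
in the cube that are outside $\mathcal A$, and let $s(\omega)=0$ elsewhere.
Then, for a universal constant $c>0$,
\begin{equation}\label{eq:tal}
 \E_\omega\sqrt{s(\omega)}\ge c\,\sigma(1-\sigma).
\end{equation}

\begin{lemma}\label{lem:sep}
Let $\cS$ be $(\theta,p^\theta)$-dispersing. If every component of $G-Z$ has
weight at most $0.55$, then $\wt(Z)=\Omega(p^\theta K^{-1/2-2\theta})$.
\end{lemma}
\begin{proof}
Let $\gamma=p^\theta K^{-2\theta}$. Call $x\in V^K$ \emph{dead} if
$\pi\{Q:(x,Q)\in Z\}\ge\gamma$, and \emph{live} otherwise. Let $\beta$ be the
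measure of the dead tuples. Since $\wt(Z)\ge\beta\gamma$, it suffices to show
$\beta=\Omega(K^{-1/2})$. We may assume $\wt(Z)\le0.05$ and $\beta\le0.1$.

For a live $x$, the vertices $(x,Q)\notin Z$ form a nonempty clique. Color $x$
by the component of $G-Z$ that contains this clique. Each color class has
measure at most $0.55+\wt(Z)\le0.6$. Hence some union $P$ of color classes has
$0.2\le\mu^K(P)\le0.6$.

For a live $x$, let $Y_x$ be the set of points that lie in no block $Q$ with
$(x,Q)\notin Z$. Then $h(Y_x)<\gamma$, and so $\mu(Y_x)<K^{-2}$. Draw
$x\sim\mu^K$, and obtain $x'$ by resampling a fixed coordinate $i$. If both are
live and have different colors, then $x'_i\in Y_x$ or $x_i\in Y_{x'}$. As $x$
and $x'$ are exchangeable,
\begin{equation}\label{eq:bad}
 \Pr[x\text{ and }x'\text{ are live and have different colors}]\le2K^{-2}.
\end{equation}

Now draw $a^0,a^1\sim\mu^K$ independently. For $\omega\in\{0,1\}^K$ let
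$x(\omega)=(a_i^{\omega_i})_i$, and apply~\eqref{eq:tal} to
$\mathcal A=\{\omega:x(\omega)\notin P\}$. Let $\omega,\omega'$ be independent
and uniform, and let $\bar\omega$ be the complement of $\omega$. The tuples
$x(\omega)$ and $x(\bar\omega)$ are independent, so
\[
 0.16\le\Pr[\omega\in\mathcal A,\ \bar\omega\notin\mathcal A]
 \le\Pr[\omega\in\mathcal A,\ \omega'\notin\mathcal A]
   +\Pr[\omega'\in\mathcal A,\ \bar\omega\notin\mathcal A]
 =2\,\E[\sigma(1-\sigma)].
\]
When $x(\omega)$ is dead, we bound $s(\omega)$ by $K$. By~\eqref{eq:bad}, the
live tuples contribute at most $2/K$ to the expectation of $s(\omega)$.
Jensen's inequality now gives
$0.08c\le\E\sqrt{s(\omega)}\le\beta\sqrt K+\sqrt{2/K}$, and the lemma follows.
\end{proof}

\begin{proposition}\label{prop:no}
If $\cS$ is $(\theta,p^\theta)$-dispersing, then $\psi(H)\ge p^{1+7\theta}M^4$.
\end{proposition}
\begin{proof}
Any chordal supergraph of $H$ has a clique $Z'$ such that each component of
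$H-Z'$ has at most $(M^2+M)/2$ vertices. We are done if $|Z'|\ge0.01M^2$.
Otherwise, let $Z$ consist of the vertices of $G$ that have all their copies in
$Z'$. The surviving copies of a component of $G-Z$ are connected in $H-Z'$, so
this component has weight at most $0.55$. By Lemma~\ref{lem:sep},
\[
 \binom{|Z'|}2=\Omega(p^{2\theta}K^{-1-4\theta})\,M^4\ge p^{1+7\theta}M^4.
 \qedhere
\]
\end{proof}

The gap between the two propositions is almost $1/p$. So is $\log|V(H)|$, as
long as the logarithm of the size of $\cS$ is a small power of $1/p$.

\section{The hardness results}\label{sec:hard}

For rational constants $0<q<q'\le1$ and $d\ge1$, the problem
$\textsc{half}(q,q',d)$ is to distinguish the following two kinds of systems.
\begin{description}
\item[Yes:] There is a $(1/2,q)$-set.
\item[No:] Every set $Y$ satisfies $h(Y)\ge q'-d\,|\mu(Y)-1/2|$.
\end{description}
We amplify this gap, however small, to the one needed in
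Section~\ref{sec:basic}. The product of two systems has the points
$V_1\times V_2$ and the blocks $Q_1\times Q_2$, both with the product
distribution. If $Y$ is a $(p,q)$-set of $\cS$, then $Y^j$ is a
$(p^j,q^j)$-set of the $j$th power $\cS^j$.

\begin{proposition}\label{prop:power}
Let $\cS$ be $(\theta,\chi)$-dispersing. Then every $g\colon V\to[0,\infty)$
satisfies
\begin{equation}\label{eq:max}
 \E_{Q\sim\pi}\max_{x\in Q}g(x)\ge\chi\|g\|_{1/\theta},
\end{equation}
where the norm is taken with respect to $\mu$. Moreover, $\cS^j$ is
$(\theta,\chi^j)$-dispersing.
\end{proposition}
\begin{proof}
The left side of~\eqref{eq:max} equals $\int_0^\infty h(\{g>t\})\,dt$. This is
at least $\chi\int_0^\infty\|1_{g>t}\|_{1/\theta}\,dt$, and~\eqref{eq:max}
follows by the triangle inequality.

Let $\cS'$, with point distribution $\mu'$, be $(\theta,\chi')$-dispersing. Let
$Y$ be a set of points of $\cS\times\cS'$, with sections $Y_x$ for $x\in V$. The
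block $Q\times Q'$ meets $Y$ exactly when $Q'$ meets $\bigcup_{x\in Q}Y_x$. By
\eqref{eq:max},
\[
 h(Y)\ge\chi'\,\E_Q\max_{x\in Q}\mu'(Y_x)^\theta
 \ge\chi\chi'\big(\E_x\,\mu'(Y_x)\big)^\theta.
\]
The second claim follows by induction.
\end{proof}

The no case of \textsc{half} is informative only for sets of measure close to
$1/2$. Our next reduction makes these the only sets that matter.

\begin{reduction}\label{red:mix}
Given an instance of $\textsc{half}(q,q',d)$, let $\tau=(q'-q)/(36d^2)$. Keep
$V$ and $\mu$. A new block is an old block with probability $\tau$, a singleton
drawn from $\mu$ with probability $2(1-\tau)/3$, and the whole of $V$ otherwise.
Call the new system $\cS_1$.
\end{reduction}

\begin{lemma}\label{lem:mix}
There are constants $\kappa,\chi\in(0,1)$, depending only on $q,q',d$, such
that $\cS_1$ has a $(1/2,\kappa\chi/\sqrt2)$-set in the yes case, and is
$(1/2,\chi)$-dispersing in the no case.
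\end{lemma}
\begin{proof}
Let $Y$ be nonempty, and put $z=\sqrt{2\mu(Y)}$ and $y=|z-1|$. A new block meets
$Y$ with probability
\[
 h_1(Y)=(1-\tau)\frac{z^2+1}3+\tau h(Y)=(1-\tau)\frac{2z+y^2}3+\tau h(Y).
\]
In the yes case we get a $(1/2,q_1)$-set, where $q_1=2(1-\tau)/3+\tau q$.

In the no case, $|\mu(Y)-1/2|\le2y$ gives $h(Y)\ge q'z-3dy$. Thus
\[
 h_1(Y)\ge\big(2(1-\tau)/3+\tau q'\big)z+\big(y^2/4-3\tau dy\big).
\]
The last term is at least $-9\tau^2d^2$. It is negative only if
$y<12\tau d\le1/2$, and then $z>1/2$. Hence it is always at least
$-18\tau^2d^2z=-\tau(q'-q)z/2$. It follows that $h_1(Y)\ge q_1'z$, where
$q_1'=q_1+\tau(q'-q)/2<0.7$. Take $\chi=\sqrt2\,q_1'$ and $\kappa=q_1/q_1'$.
\end{proof}

Powers of $\cS_1$ have an arbitrarily large gap, but it is only a small power
of the density of the set. We fix this by sprinkling, as in the study of
thresholds of random graphs. Let $1/\theta$ be an integer, and put
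\[
 \rho=8^{-1/\theta},\qquad\eta=\rho^{1/\theta},\qquad\ell=4/\eta.
\]
Choose a constant $j$ so large that $2\ell^3\kappa^j\le\rho$ and
$b=2^j\rho/\ell$ is an integer. Put $k=\ell b$ and
$r=\lceil\ell^3\sqrt b/\chi^j\rceil$.

\begin{reduction}\label{red:sprinkle}
Write $\cS_1^j=(V,\mu,\cE,\pi)$. The system $\cS_2$ has the points $V^k$, with
distribution $\mu^k$. With probability $\rho$, its block is the whole of $V^k$.
Otherwise its block is $U^k$, where $U\subseteq V$ is the union of $2k$ points
drawn from $\mu$ and $r$ blocks drawn from $\pi$, all independently.
\end{reduction}

All parameters are constants, so this takes polynomial time. Let
$p_0=1-(1-2^{-j})^k$. Since $k2^{-j}=\rho$, we have $\rho/2\le p_0\le\rho$ and
$p_0^\theta\le1/8$.

\begin{lemma}\label{lem:sprinkle}
The system $\cS_2$ has a $(p_0,p_0^{1-\theta})$-set in the yes case, and is
$(\theta,p_0^\theta)$-dispersing in the no case.
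\end{lemma}
\begin{proof}
In the yes case, $\cS_1^j$ has a $(2^{-j},\kappa^j\chi^j2^{-j/2})$-set $Y$. The
tuples with an entry in $Y$ have measure $p_0$. The block $U^k$ contains such a
tuple only if $U$ meets $Y$. Hence a block meets this set of tuples with
probability at most
\[
 \rho+2\rho+r\kappa^j\chi^j2^{-j/2}
 \le3\rho+2\ell^3\kappa^j\sqrt{b2^{-j}}\le4\rho\le8p_0\le p_0^{1-\theta}.
\]

In the no case we show that $\cS_2$ is even $(\theta,1/2)$-dispersing. Every
nonempty set is met with probability at least $\rho=\eta^\theta$. It therefore
suffices to prove that $\Pr[U^k\cap B\neq\emptyset]\ge1/2$ whenever
$\mu^k(B)\ge\eta$. For $W\subseteq V$ define
\[
 F(W)=\Pr_{y_1,\dots,y_b\sim\mu}
 \big[(W\cup\{y_1,\dots,y_b\})^k\cap B\ne\emptyset\big].
\]
This function is nondecreasing, so $g_W(x)=F(W\cup\{x\})-F(W)$ is nonnegative.
By Proposition~\ref{prop:power},
\begin{equation}\label{eq:gain}
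 \chi^j\|g_W\|_2\le\E_Q\max_{x\in Q}g_W(x)\le\E_Q[F(W\cup Q)-F(W)].
\end{equation}
Next, $F(W\cup\{x\})$ is the expectation of a symmetric Boolean function of
$b+1$ independent points, conditioned on one of them. After centering, these
$b+1$ conditional expectations are projections onto mutually orthogonal
subspaces. Hence $\Var g_W\le1/(b+1)$, and consequently
\begin{equation}\label{eq:var}
 \Var g_W\le\|g_W\|_2/\sqrt b.
\end{equation}

Let $x_1,\dots,x_{k-b}$ be the first $k-b$ points drawn for $U$, and let $R_i$
be the union of its first $i$ blocks. Put
$W_i=\{x_1,\dots,x_{k-b-1}\}\cup R_i$. As $0\le F\le1$, there is a fixed $i<r$
with $\E[F(W_{i+1})-F(W_i)]\le1/r$. By~\eqref{eq:gain},
$\E\|g_{W_i}\|_2\le1/(r\chi^j)$.

Consider $Z=F(\{x_1,\dots,x_{k-b}\}\cup R_i)$. The Efron--Stein inequality
bounds the variance of a function of independent variables by the sum of its
expected variances in the single variables. By symmetry and~\eqref{eq:var},
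\[
 \E\Var(Z\mid R_i)\le\frac{k}{r\chi^j\sqrt b}\le\ell^{-2}.
\]
For every $R_i$ we have $\E[Z\mid R_i]\ge\mu^k(B)\ge4/\ell$. By Chebyshev's
inequality, $Z\ge2/\ell$ with probability at least $3/4$. The last $k$ points
drawn for $U$ form $\ell$ independent groups of $b$ points, and each group
completes a tuple of $B$ with conditional probability $Z$. Thus $U^k$ meets $B$
with probability at least $\frac34(1-e^{-2})>1/2$.
\end{proof}

\begin{lemma}\label{lem:main}
Suppose that the hypothesis of Theorem~\ref{thm:hard} holds. Then there is a
constant $C$, depending only on $\epsilon$, such that for all fixed $q,q',d$,
instances of $\textsc{half}(q,q',d)$ of size $\nu$ can be decided in time
$2^{O(\log^C\nu)}$.
\end{lemma}
\begin{proof}
We may assume that $\epsilon<1$ and that the algorithm is for chordal
completion. Fix $\theta\le\epsilon/12$ with $1/\theta$ an integer, and
construct $\cS_2$. Let $i$ be the least integer for which $p=p_0^i$ is at most
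$(\log\nu)^{-1/\theta}$. By Lemma~\ref{lem:sprinkle} and
Proposition~\ref{prop:power}, the system $\cS_2^i$ has a
$(p,p^{1-\theta})$-set in the yes case, and is $(\theta,p^\theta)$-dispersing in
the no case. Apply Reduction~\ref{red:graph} to it. For large $\nu$,
\[
 \log|V(H)|=O(Ki\log\nu)\le p^{-1-2\theta}=O(\log^{2+1/\theta}\nu).
\]
By Propositions~\ref{prop:yes} and~\ref{prop:no}, the gap in $\psi(H)$ is at
least $p^{-(1-10\theta)}$. The ratio of the algorithm on $H$ is at most
$p^{-(1+2\theta)(1-\epsilon)}$, which is smaller. So we can take
$C=2+1/\theta$.
\end{proof}

It remains to supply hard instances of \textsc{half}. Below, $w(\partial S)$ is
the total weight of the edges with exactly one end in $S$.

\begin{lemma}[{\cite[Lemma 3]{bonnet}}, based on \cite{openai}]
\label{lem:bonnet}
Let $\zeta=1/40000$. For every integer $R\ge1$, there is a constant $W$ and a
polynomial time reduction from \textsc{3sat} to graphs $J$ with nonnegative
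rational edge weights $w$ of total at most $W$, with the following properties.
Let $u$ be the uniform distribution on $V(J)$. If the formula is satisfiable,
then some $S$ has $\zeta\le u(S)\le1-\zeta$ and $w(\partial S)\le1$. Otherwise,
every $S$ has $w(\partial S)\ge R\,u(S)(1-u(S))$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
By Lemma~\ref{lem:main}, it suffices to show that \textsc{half} is NP-hard for
some constants. Use Lemma~\ref{lem:bonnet} with $R=16/\zeta$. After adding
loops, we may assume that the total weight is exactly $W$, a positive integer.
Draw edges with probability $w/W$, and let $\lambda$ be the distribution of a
random end of a random edge. Put $a=1/(2-\zeta)$ and $b=a\zeta/2$, and let
$\mu=au+b\lambda$ on $V(J)$.

Let $Z$ be an even common denominator of these masses. Distribute the remaining
mass $1-a-b$ over $O(\log Z)$ new points, with masses $1/Z,2/Z,4/Z,\dots$ and a
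remainder. Every multiple of $1/Z$ up to $1-a-b$ is then the mass of a set of new
points. A block is a random edge with probability $b$. Otherwise it is a
singleton drawn from $(\mu-b\lambda)/(1-b)$. For every set $Y$, with
$S=Y\cap V(J)$, we get
\[
 h(Y)=\mu(Y)+\frac b{2W}\,w(\partial S).
\]
Let $q=1/2+b/(2W)$, $q'=1/2+b/W$, and $d=4/(a\zeta)$.

If the formula is satisfiable, then each side of the promised cut has mass at
most $a(1-\zeta)+b=1/2$. Adding suitable new points to one side gives a
$(1/2,q)$-set.

Suppose that it is unsatisfiable. If $|\mu(Y)-1/2|\le a\zeta/4$, then
$\zeta/4\le u(S)\le1-\zeta/4$. Hence $w(\partial S)\ge R\zeta/8=2$, and
$h(Y)\ge q'-|\mu(Y)-1/2|$. For all other $Y$, the required bound
$q'-d|\mu(Y)-1/2|$ is negative.
\end{proof}

\begin{lemma}[\cite{khot}]\label{lem:khot}
For every sufficiently small $\delta>0$, there is an integer $d$ and a
randomized $2^{O(n^\delta)}$-time reduction that maps a formula of size $n$ to
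a set $V$ and a distribution on $V^d$ with uniform marginals. With high
probability the following holds. If the formula is satisfiable, then some set of
$|V|/2$ elements contains all entries of a random tuple with probability at
least $1.5\cdot2^{-d}$. Otherwise, this probability is at most $1.1\cdot2^{-d}$
for every set of $|V|/2$ elements.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:hard2}]
Regard the tuples in Lemma~\ref{lem:khot} as blocks, and let $\mu$ be uniform.
Adding or removing one point changes $h$ by at most $d/|V|$. Taking complements
of sets, we see that this system is an instance of
$\textsc{half}(1-1.5\cdot2^{-d},\,1-1.1\cdot2^{-d},\,d)$. By
Lemma~\ref{lem:main}, it can be decided in time $2^{O(n^{C\delta})}$, where $C$
does not depend on $\delta$.
\end{proof}

\section{The approximation algorithm}\label{sec:alg}

In this section $G$ is the input graph. We may assume that it has no isolated
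vertices. Feige et al.~\cite{fhl} find a tree decomposition of width
$O(k\sqrt{\log k})$, in randomized polynomial time, for a graph of treewidth $k$.
We fix $\alpha=\Theta(\sqrt{\log n})$ such that, on every induced subgraph $F$ of
$G$, their algorithm returns bags of size at most
$\alpha(\operatorname{tw}(F)+1)$. As is customary, we disregard the numerical
error in solving semidefinite programs.

\subsection{Reducing the number of neighbors}

The next lemma is the structure theorem of Arora et al.~\cite{arv} when
$\Delta=\Theta(1/\sqrt{\log M})$. We need it for larger $\Delta$. The proof is
their chaining argument, as refined by Lee~\cite{lee} and presented with
expected maxima in~\cite{rothvoss}, applied to Gaussian tails.

\begin{lemma}\label{lem:arv}
There is a constant $0<c_1\le1/3$ with the following property. Let
$z_1,\dots,z_M$ be vectors such that $d(i,j)=\|z_i-z_j\|^2$ satisfies the
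triangle inequality. Suppose that for each $i$, at least $M/2$ indices $j$ have
$d(i,j)>1/6$. Given $0<\Delta\le c_1$, we can find in randomized polynomial time
two sets of at least $e^{-O(1+\Delta^2\log M)}M$ indices each, whose distance is
larger than $\Delta$.
\end{lemma}
\begin{proof}
Let $\lambda=1+12\Delta\sqrt{(\ln M)/c_1}$. Let $16\delta$ be the probability
that a standard normal variable exceeds $\sqrt6\lambda$, so that
$\delta\ge e^{-O(\lambda^2)}$. We choose $c_1$ so small that
$\xi=e^{-\lambda^2/(32c_1)}$ is at most $\delta^2/20$ for all $\lambda\ge1$.

Draw a standard Gaussian vector $g$. The pair $(i,j)$ is \emph{stretched} if
$\langle g,z_j-z_i\rangle\ge\lambda$, and we call $j$ its upper end. Scanning
the unordered pairs in a fixed order, greedily pick a maximal matching of
stretched pairs at distance at most $\Delta$. We claim that its expected size is
at most $\delta M$.

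Suppose otherwise. Repeatedly discard an index that is matched to a remaining
index with probability at most $\delta$. A nonempty set $X$ remains. As $g$ and
$-g$ give the same matching with the ends reversed, each $j\in X$ is the upper
end of a matched pair within $X$ with probability at least $\delta/2$. For
$0\le k\le k_0=\lfloor c_1/\Delta\rfloor$ let
\[
 Z_k(i)=\max\{\langle g,z_j-z_i\rangle:d(i,j)\le k\Delta\},
 \qquad\Phi_k(i)=\E Z_k(i).
\]
The standard bound on Gaussian maxima gives $\Phi_k(i)\le\sqrt{2c_1\ln M}$.
Since $Z_k(i)$ is $\sqrt{c_1}$-Lipschitz in $g$, it deviates from its mean by
$\lambda/4$ or more in a given direction with probability at most $\xi$. If
$d(i,j)\le\Delta$, then $Z_{k+1}(i)\ge Z_k(j)+\langle g,z_j-z_i\rangle$, and so
$\Phi_{k+1}(i)\ge\Phi_k(j)$.

We construct nonempty sets $S_k\subseteq X$ on which $\Phi_k\ge\sigma_k$,
starting from $S_0=X$ and $\sigma_0=0$. Let $\Gamma$ consist of the indices in
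$X$ within distance $\Delta$ of $S_k$. If $|\Gamma|\ge4|S_k|/\delta$, take
$S_{k+1}=\Gamma$ and $\sigma_{k+1}=\sigma_k$. Otherwise, take
$\sigma_{k+1}=\sigma_k+\lambda/2$ and
$S_{k+1}=\{i\in\Gamma:\Phi_{k+1}(i)\ge\sigma_{k+1}\}$.

In the latter case, at least $(\delta/2-\xi)|S_k|$ matched pairs $(i,j)$ within
$X$, in expectation, have $j\in S_k$ and $Z_k(j)\ge\sigma_k-\lambda/4$. Their
lower ends are distinct members of $\Gamma$ with
$Z_{k+1}(i)\ge\sigma_k+3\lambda/4$. In expectation, at most $\xi|\Gamma|$ of them
lie outside $S_{k+1}$. Hence
\[
 |S_{k+1}|\ge(\delta/2-\xi-4\xi/\delta)|S_k|\ge\delta|S_k|/4.
\]
Since $|S_{k_0}|\le|S_0|$, at least half of the steps are of the second kind.
Thus $\sigma_{k_0}\ge k_0\lambda/4\ge c_1\lambda/(8\Delta)>\sqrt{2c_1\ln M}$.
This contradiction proves the claim.

The expected number of stretched pairs is at least $8\delta M^2$, and each index
is in at most $M$ of them. By the claim, the unmatched indices span at least
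$6\delta M^2$ stretched pairs in expectation. So they span more than
$2\delta M^2$ with probability at least $4\delta\ge M^{-O(1)}$. We repeat the
experiment until this happens.

Let $U_1$ and $U_2$ consist of the $\lceil\delta M\rceil$ unmatched indices with
the smallest and the largest values of $\langle g,z_i\rangle$. Every pair in
$U_1\times U_2$ is stretched. Otherwise each stretched pair of unmatched indices
would have an end strictly below the top of $U_1$ or strictly above the bottom
of $U_2$, and there would be fewer than $2\delta M^2$ of them. Since the
matching is maximal, $d(U_1,U_2)>\Delta$.
\end{proof}

Let $G[S]$ be connected and $\emptyset\ne A\subseteq N(S)$. A set
$Y\subseteq S$ is a \emph{$\sigma$-splitter} if every component of $G[S]-Y$ has
at most $\sigma|A|$ neighbors in $A$. Let $c_0=c_1/480$.

\begin{lemma}\label{lem:split}
In randomized polynomial time we can find a $5/6$-splitter $Y$ such that
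\begin{enumerate}
\item[(a)] $|Y|=O(\log n)\cdot|Y^*|$ for every $3/4$-splitter $Y^*$; and
\item[(b)] $|Y|=O\big(\sqrt{\log n}+\frac{|B|}{|A|}\log n\big)\cdot|B\cap S|$
for every set $B$ of at most $c_0|A|$ vertices such that each component of
$G-B$ contains at most $2|A|/3$ vertices of $A$.
\end{enumerate}
\end{lemma}
\begin{proof}
We compute several $5/6$-splitters and return the smallest. Note that $Y^*$ and
$B\cap S$ are nonempty.

All candidates come from region growing~\cite{gvy}. We will have a pseudometric
$d$ and lengths $x_v\ge0$ with $d(u,v)\le x_u+x_v$ for the edges $uv$. Round each
length in $S$ up to a positive multiple of $1/n$, which increases $x(S)$ by at
most one. Let $R\subseteq S$ be the set of remaining vertices, and let
$\emptyset\ne U\subseteq R$ be a \emph{seed}. Give each $v\in R$ the interval
$[d(v,U)-x_v,\,d(v,U)+x_v]$. The intervals of adjacent vertices intersect.

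For $r>0$, let $C$ consist of the vertices whose intervals contain $r$, and $W$
of those whose intervals lie to the left of $r$. Then $U\subseteq W\cup C$, and
$C$ separates $W$ from the rest of $R$. Let $f(r)$ be the total length of the
parts of the intervals to the left of $r$. Then $f(0)\ge x(U)$ and
$f(r)\le2x(W\cup C)\le 2x(R)$, while $f'(r)=|C|$ apart from the endpoints of the
intervals. So for any $\rho>0$ we can find $r\in(0,\rho)$ with
\begin{equation}\label{eq:region}
 |C|\le\frac2\rho\ln\frac{2x(R)}{x(U)}\cdot x(W\cup C).
\end{equation}
We add $C$ to $Y$, remove $W\cup C$ from $R$, and repeat. In the end each
component of $G[S]-Y$ lies in one of the sets $W$. Every $v\in W$ satisfies
$d(v,U)+x_v<\rho$.

(a) Minimize $x(S)$ over $d$ and $x$ as above on $G[S]$, and variables
$y_{va}\ge0$, subject to
\[
 y_{va}\ge1-d(v,u)-x_u\quad(v\in S,\ a\in A,\ u\in N(a)\cap S),\qquad
 \sum_{a\in A}y_{va}\le\tfrac34|A|\quad(v\in S).
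\]
This linear program has value at most $|Y^*|$. Indeed, let $x$ be the indicator
of $Y^*$, and give distinct vertices distance zero if they are in the same
component of $G[S]-Y^*$, and distance one otherwise. We use $\rho=1/10$, and take
as seed a vertex $v\in R$ of largest length. Every neighbor $a\in A$ of $W$ has
$y_{va}>9/10$, so there are at most $5|A|/6$ of them. Summing~\eqref{eq:region}
gives the bound.

(b) For each integer $0\le t\le c_0|A|$, minimize $x(S)$ over $d$ and $x$ as
above on $G[S\cup A]$, subject to
\[
 d(u,v)=\|z_u-z_v\|^2\le2,\qquad x_v\le2,\qquad x(A)\le2t,\qquad
 \sum_{a\in A}d(v,a)\ge\tfrac23|A|\quad(v\in S),
\]
where the $z_v$ are unit vectors. For $t=|B|$, this semidefinite program has
value at most $2|B\cap S|$. Indeed, let $x$ be twice the indicator of $B$, and
assign orthonormal vectors to the components of $G-B$ and the vertices of $B$.
The constraints imply that at most $4|A|/5$ vertices of $A$ lie within distance
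$1/3$ of any $v\in S$. We use
\[
 \Delta=\frac{240t}{|A|}+\frac{c_1}{2\sqrt{\log n}}\le c_1,
 \qquad\rho=\Delta/4.
\]

If a ball of radius $1/6$ around a vertex of $R$ contains more than half of
$x(R)$, its vertices in $R$ form the seed. Otherwise, apply Lemma~\ref{lem:arv}
to $nx_v$ copies of $z_v$ for each $v\in R$. Of the two resulting sets, take as
seed the one with fewer vertices of $A$ within distance $\Delta/2$. In both
cases $x(U)\ge e^{-O(1+\Delta^2\log n)}x(R)$, and at most $4|A|/5$ vertices of
$A$ lie within distance $\Delta/2$ of $U$.

A neighbor $a\in A$ of $W$ has $d(a,U)<\Delta/4+x_a$. At most
$8t/\Delta\le|A|/30$ vertices of $A$ have $x_a\ge\Delta/4$. So $W$ has at most
$5|A|/6$ neighbors in $A$. Summing~\eqref{eq:region} gives
$|Y|=O(1/\Delta+\Delta\log n)\cdot x(S)$, as required.
\end{proof}

\subsection{Building the tree decomposition}

We use the following standard way of cutting up a tree; see,
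e.g.,~\cite{flms} for the closure step.

\begin{proposition}\label{prop:mark}
Let $y$ items be assigned to the nodes of a tree, and let $b>0$. We can mark at
most $2y/b$ nodes so that each \emph{region}, i.e., each component of the
unmarked nodes, has fewer than $b$ items and at most two marked neighbors.
\end{proposition}
\begin{proof}
Root the tree and process it in postorder. When the subtree of a node has at
least $b$ items left, mark the node and discard them. Then close the marked
set under lowest common ancestors. This at most doubles its size, and leaves at
most one marked node directly below each region.
\end{proof}

The algorithm has one stage for each power of two $D$, in decreasing order.
After stage $D$ it has a set $X_D\subseteq V(G)$ such that each component of
$G-X_D$ has at most $7D$ neighbors. It also has
\begin{itemize}
\item a tree decomposition of $G-X_D$ with bags of size at most $D$; and
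\item a rooted tree decomposition $\mathcal T$ of $G[X_D]$, such that the
neighborhood of each component of $G-X_D$ is contained in a bag.
\end{itemize}
For the smallest power of two $D\ge n$, take $X_D=\emptyset$. Each later stage
starts with $X=X_{2D}$ and $Y=\emptyset$, and has three steps.

\emph{Step 1: halve the width.} Root the decomposition of $G-X$ and process it
in postorder. At a node $u$, let $V_u$ be the set of vertices that appear in its
subtree and have not been discarded. Run the algorithm of~\cite{fhl} on
$G[V_u]$. If it returns a bag larger than $D$, add the bag of $u$ to $Y$ and
discard $V_u$.

Consider a component of $G-X-Y$, and let $u$ be the highest node where it
appears. A node that discards one of its vertices is a proper ancestor of $u$.
So the component is contained in $V_u$, and the call at $u$ returned bags of size
at most $D$. This gives the required decomposition of $G-X-Y$.

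\emph{Step 2: reduce the neighbors in $X$.} Perform 15 rounds. In a round,
consider every component $S$ of $G-X-Y$ for which $A=N(S)\cap X$ has more than
$D$ vertices, and add the splitter from Lemma~\ref{lem:split} to $Y$. Since
$14\cdot(5/6)^{15}<1$, each component ends with at most $D$ neighbors in $X$.

\emph{Step 3: extend $\mathcal T$.} For each component $S$ of $G-X$, take its
old decomposition, with bags of size at most $2D$. Assign each vertex of
$Y\cap S$ to a node containing it, and apply Proposition~\ref{prop:mark} with
$b=2D$. Let $Y_S$ be the union of $Y\cap S$ and the marked bags, so that
$|Y_S|\le3|Y\cap S|$. Contract each region and restrict the bags to $Y_S$. This
is a tree decomposition of $G[Y_S]$ with bags of size at most $6D$. Each
component of $G[S]-Y_S$ appears in only one region, so its neighbors in $Y_S$ lie
in one bag. Add $N(S)$ to all these bags, and attach the result below a bag of
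$\mathcal T$ that contains $N(S)$.

The set $X_D=X\cup\bigcup_SY_S$ has all the required properties, and the new bags
of $\mathcal T$ have size at most $20D$.

For the analysis, fix an optimal chordal supergraph $G^*$, and a tree
decomposition $T^*$ whose bags are cliques of $G^*$. Let
$w(v)=\deg_{G^*}(v)+1$. Every vertex $v$ in a bag $B$ has $w(v)\ge|B|$, and
$\sum_vw(v)\le4\psi(G)$.

\begin{lemma}\label{lem:stage}
There is a constant $\beta>0$ such that in every stage,
\[
 |X_D|\le\frac32|X_{2D}|+O(\log n)\frac{W_D}D,
 \qquad\text{where }W_D=\sum_{v:\,w(v)\ge\beta D/\alpha}\min\{w(v),D\}.
\]
\end{lemma}
\begin{proof}
Let $\beta\le c_0$ be a small constant. The sets $V_u$ discarded in Step~1 are
disjoint. Each has $\operatorname{tw}(G[V_u])+1>D/\alpha$, and hence contains a
clique of $G^*$ on more than $D/\alpha$ vertices. It contributes at least
$D^2/\alpha^2$ to $W_D$ and at most $2D$ vertices to $Y$. So Step~1 adds at most
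$2\alpha^2W_D/D$ vertices.

For Step~2, assign each vertex of $X$ to a node of $T^*$ containing it. Apply
Proposition~\ref{prop:mark} with $b=D/3$, which marks at most $6|X|/D$ nodes.
Consider a pair $(S,A)$ treated in some round, so that $D<|A|\le14D$.

We claim that for some \emph{marked} node $u$, each component of $T^*-u$ is
assigned at most $2|A|/3$ vertices of $A$. Take a node whose removal leaves at
most $|A|/2$ in each component. If it is unmarked, then its region has fewer than
$|A|/3$ vertices of $A$. Removing this region leaves at most two subtrees. One of
them has more than $|A|/3$ and at most $|A|/2$ vertices of $A$, and its node
adjacent to the region serves as $u$. Let $B$ be the bag of $u$. There are three
cases.

\emph{Case 1: $|B|>c_0|A|$.} We show that $Y^*=\{v\in S:w(v)>c_0|A|\}$ is a
$3/4$-splitter. A component $C$ of $G[S]-Y^*$ avoids $B$, so it appears in a
single component $T'$ of $T^*-u$. Among the bags meeting $C$, the one closest to
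$u$ has size at most $c_0|A|$. It contains every neighbor of $C$ in $A$ that is
assigned outside $T'$. Thus $C$ has at most $(2/3+c_0)|A|\le3|A|/4$ neighbors in
$A$. By Lemma~\ref{lem:split}(a), we add $O(\log n)|Y^*|$ vertices, and each
vertex of $Y^*$ contributes at least $c_0D$ to $W_D$.

\emph{Case 2: $\beta D/\alpha\le|B|\le c_0|A|$.} By Lemma~\ref{lem:split}(b), we
add $O(\beta^{-1}\log n)\,|B|\,|B\cap S|/D$ vertices. Each vertex of $B\cap S$
contributes at least $|B|$ to $W_D$.

\emph{Case 3: $|B|<\beta D/\alpha$.} By Lemma~\ref{lem:split}(b), we add
$O(\alpha)|B\cap S|$ vertices.

The sets $S$ of one round are disjoint. So the first two cases add
$O(\beta^{-1}\log n)W_D/D$ vertices in total. In the third case, the sets
$B\cap S$ are disjoint subsets of the union of the marked bags of size less than
$\beta D/\alpha$. This union has at most $6\beta|X|/\alpha$ vertices, so the
third case adds $O(\beta)|X|$ vertices, with an absolute hidden constant. There
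are 15 rounds, and Step~3 at most triples $|Y|$. The lemma follows when $\beta$
is small enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
After the stage $D=1$, the graph $G-X_1$ has no edges. Attach the bag $N[v]$, of
size at most eight, to $\mathcal T$ for each $v\notin X_1$. Return the chordal
supergraph obtained by turning all bags into cliques. Each of its edges lies in
the highest bag of one of its ends. Hence it has at most $20\Sigma+8n$ edges,
where $\Sigma=\sum_DD|X_D|$. Lemma~\ref{lem:stage} gives
\[
 \Sigma\le\frac34\Sigma+O(\log n)\sum_DW_D.
\]
A vertex $v$ contributes at most $2w(v)$ in total to the terms with
$D\le w(v)$. It contributes $w(v)$ to each of the $O(\log\log n)$ terms with
$w(v)<D\le\alpha w(v)/\beta$, and nothing to the others. Therefore
$\Sigma=O(\log n\log\log n)\,\psi(G)$. Since $n\le2\psi(G)$, the theorem follows.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

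Lemma~\ref{lem:main} holds equally for randomized algorithms. Thus, unless NP has
randomized quasi-polynomial time algorithms, the ratio $(\log n)^c$ can be
achieved for chordal completion in randomized polynomial time for every $c>1$,
and for no $c<1$.

For minimum fill-in we have proved only the lower bound. Theorem~\ref{thm:alg}
gives the ratio $O(\log n\log\log n)$ when $m=O(\varphi(G))$. On a dense graph
that is almost chordal, however, it may add far too many edges. We leave open
whether minimum fill-in has a polylogarithmic ratio on all graphs.

Our reductions rely on products. This is why they take quasi-polynomial time,
whereas the second reduction of Cao and Sandeep~\cite{cs} has linearly many
vertices and so also excludes $2^{O(n^{1-\delta})}$-time approximation schemes
under the Exponential Time Hypothesis. We do not know whether a power of
$\log n$ is NP-hard to achieve, or whether every constant ratio requires almost
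exponential time. Our graphs also have large degrees, so the best ratio on
graphs of bounded degree remains open.

\end{document}
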